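# The square-root error term in the second main theorem for semi-abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** The level one second main theorem of Noguchi, Winkelmann and Yamanoi has error term $\epsilon T_f(r)$. We replace it by $T_f(r)^{1/2+\epsilon}$, for every Zariski dense entire curve in every semi-abelian variety and for all its jet lifts. The exponent $1/2$ is optimal on every semi-abelian variety of dimension at least two. For tori we also find the optimal exponent $1/s$ in codimension $s$. The underlying counting theorem allows slowly moving targets.

## 1. Introduction

Let $A\ne0$ be a complex semi-abelian variety and $f:\mathbb C\to A$ a holomorphic curve with Zariski dense image. We use the notation of [NWY08]. In particular, $X_k(f)$ is the Zariski closure of the $k$-jet lift $J_k(f)$, and $N_l$ is the counting function truncated at level $l$. The symbol $\|$ means "for all $r$ outside a set of finite Lebesgue measure". That set may depend on all the data, including $\epsilon$.

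### Known results

For a reduced subvariety $Z\subsetneq X_k(f)$ and a suitable compactification, the Main Theorem of [NWY08] states that
$$T(r;\omega_{\bar Z,J_k(f)})\le N_1(r;J_k(f)^*Z)+\epsilon T_f(r)\ \|.$$
The term $N_1$ can be omitted if $\operatorname{codim}Z\ge2$. The abelian case is due to Yamanoi [Y04]. The error cannot be logarithmic [NWY02, Example 5.36].

Later work treats ramified coverings [Y15], greatest common divisors [LW], moving targets in tori [GSW], curves highly ramified over a toric boundary [RW], and maps from $\mathbb C^p$ [W]. To my knowledge, none of it improves the error $\epsilon T_f$ for general entire curves.

A power saving is known for curves of finite order $d$ in a torus. Yao [Yao, Corollary 1.7] proves that, in codimension at least two, the counting function is $O(r^{\lfloor d/2\rfloor})$ for $d\ge2$ and polylogarithmic for $d=1$. For algebraic curves of bounded genus in abelian varieties, Dolce and Zucconi [DZ] bound multiplicities polylogarithmically in the degree. Both papers count lattice points on definable sets. An arbitrary entire curve does not provide such a set.

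We will use the following result.

**Theorem A** ([NWY08, §4]). *For reduced $Z\subsetneq X_k(f)$ there are a compactification of $X_k(f)$ and an integer $l_0$ such that*
$$T(r;\omega_{\bar Z,J_k(f)})\le N_{l_0}(r;J_k(f)^*Z)+O(\log r+\log T_f(r))\ \|.$$
*If $k=0$ and $Z=D$ is a divisor, the compactification can be chosen smooth, equivariant and independent of $f$, and $T_f(r)$ can be replaced by $T_f(r;L(\bar D))$.*

### New results

**Theorem 1.** *Let $f:\mathbb C\to A$ be Zariski dense, let $Z\subsetneq X_k(f)$ be a reduced subvariety, and let $\epsilon>0$. With the compactifications of Theorem A, the following hold.*

1. *We have*
$$T(r;\omega_{\bar Z,J_k(f)})\le N_1(r;J_k(f)^*Z)+T_f(r)^{1/2+\epsilon}\ \|.$$
2. *If $\operatorname{codim}_{X_k(f)}Z\ge s\ge2$, then*
$$T(r;\omega_{\bar Z,J_k(f)})\le T_f(r)^{\kappa+\epsilon}\ \|,$$
*where $\kappa=1/s$ if $A$ is an algebraic torus and $\kappa=1/2$ otherwise.*
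3. *For a reduced effective divisor $D\neq0$ on $A$,*
$$T_f(r;L(\bar D))\le N_1(r;f^*D)+T_f(r;L(\bar D))^{1/2+\epsilon}\ \|.$$

**Proposition 2.** *For every $A$ of dimension at least two, the exponent $1/2$ cannot be lowered in (1), in (3), or in (2) with $s=2$. For $A=\mathbb G_m^n$ and $2\le s\le n$, the exponent $1/s$ cannot be lowered.*

For finite order curves in tori, Yao's bound has no $\epsilon$. I do not know whether $\epsilon$ can be removed in general.

Theorem 1 comes from a result on moving targets, which needs some definitions.

- A function $\phi(r)\ge0$ is *subpower* if $\phi\le T_f^\epsilon\ \|$ for every $\epsilon>0$.
- An entire function $g$ is *slow* if $\log^+M(r,g)$ is subpower, where $M$ is the maximum modulus. Slow functions form a ring $\mathcal R_f$, with fraction field $K_f$.
- We regard $f$ as a point of $A$ over the field $\mathcal M$ of meromorphic functions. It is *generic* over $K\subset\mathcal M$ if it lies in no proper closed subset of $A_K$.
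- A *moving subscheme* is a closed subscheme $\mathcal Z\subset A_{\mathcal R_f}$ defined locally on $A$ by finitely many equations $P_j\in\mathcal R_f\otimes\mathcal O_A$. The divisor $f^*\mathcal Z$ has order $\min_j\operatorname{ord}_zP_j(z,f(z))$ at $z$.

The empty scheme has infinite codimension.

**Theorem 3.** *Suppose that $f$ is generic over $K_f$ and that $\mathcal Z_{K_f}$ has codimension at least $s\ge2$. With $\kappa$ as above, for every $\epsilon>0$,*
$$N(r;f^*\mathcal Z)\le T_f(r)^{\kappa+\epsilon}\ \|.$$

### Method

To each intersection point $z$ we attach the period $\lambda(z)$ that moves $\log f(z)$ into a fundamental domain. After passing to a quotient of $A$, these periods lie on few algebraic curves. This follows the Pila–Zannier strategy [PZ] of combining the determinant method [BP] with Ax's theorem.

The main new step is Proposition 4.2, which replaces definability by the construction of derivations on a valued ultrapower. It borrows ideas from Yomdin's quantitative Sard theorem, Habegger's counting of points near definable sets, and Hrushovski's wide types. Lemma 6.1 is an analytic relative of Abhyankar's inequality.

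## 2. Preliminaries and reduction to Theorem 3

Write
$$0\to G=\mathbb G_m^q\to A\xrightarrow{\pi}A_0\to0$$
with $A_0$ abelian. Put $V=\operatorname{Lie}A=\mathbb C^n$ and $\Lambda=\ker(\exp:V\to A)$. We also write $\pi$ for the map $V\to\operatorname{Lie}A_0$.

With $\mathbb R^q\subset\mathbb C^q=\operatorname{Lie}G$, we have $V=\Lambda_{\mathbb R}\oplus\mathbb R^q$. The projection onto $\mathbb R^q$ is $\operatorname{Re}\ell$ for a complex linear map $\ell:V\to\mathbb C^q$, and $(\pi,\ell)$ is an isomorphism. Write $f=\exp F$ with $F$ entire.

### Growth

We have the standard comparison (cf. [NWY02, §3])
$$1+T_f(r)\asymp1+\int_0^{2\pi}\big(|\pi F|^2+|\operatorname{Re}\ell F|\big)(re^{i\theta})\,d\theta.\tag{2.1}$$
Indeed, $\sum|\operatorname{Re}\ell_j|$ is a Weil function for the boundary of the $(\mathbb P^1)^q$-bundle compactifying $A$. This boundary, plus the pull-back of a sufficiently ample divisor on $A_0$, is ample.

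The Poisson and Schwarz formulas then give
$$M(r,F)+M(r,\pi F)^2\ll\frac R{R-r}\,(1+T_f(R))\qquad(r<R).\tag{2.2}$$
Hence $T_f\gg r$. If $F$ is polynomial, then $T_f\asymp r^d$ for some $d$. Otherwise $\log T_f/\log r\to\infty$.

**Lemma 2.1.** *Let $\phi\ge1$ be continuous, nondecreasing and subpower. There is a subpower function $L\ge3+\log T_f$ such that*
$$\phi(r+3r/L)\le L,\qquad T_f(r+3r/L)\ll T_f(r)\ \|.$$

*Proof.* If $F$ is polynomial, take $L=3+\log T_f+\phi(2r)$. Otherwise the function $r$ is subpower. For $\psi=\phi+\log T_f$, Borel's lemma gives $\psi(r+\psi^{-2})\le\psi(r)+1\ \|$. Take $L=3r\psi^2$. ∎

By Cauchy's inequality and (2.2), $\mathcal R_f$ is therefore a differential ring containing $z$ and the components of $F$.

### Differential algebra

Let $\omega$ be the invariant $V$-valued one-form on $A$. For a point $x\in A(E)$ and a $\mathbb C$-derivation $D$ of a field $E$, the logarithmic derivative $\omega(Dx)\in E^n$ is additive in $x$. It vanishes exactly when $x$ is $D$-constant.

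Recall that a differential subfield is linearly disjoint, over its own constants, from the constants of the ambient field. The next two arguments are standard in Kolchin's differential Galois theory.

**Lemma 2.2.** *Let $K\subset\mathcal M$ be a differential field containing $\mathbb C(F')$, over which $f$ is generic. Every solution of $\omega(\partial x)=F'$ in a differential extension $E$ of $K$ is generic over $K$.*

*Proof.* In $\operatorname{Frac}(E\otimes_KK(f))$ the point $c=x-f$ is constant. The fields $K(f)$ and $\mathbb C(c)$ are linearly disjoint over $\mathbb C$. Hence $f$, and so also $x=f+c$, is generic over $K(c)$. ∎

**Lemma 2.3.** *There are a connected algebraic subgroup $H\ne0$ and a decomposition $f=f_H+g$ into entire curves, such that $g\in A(K_f)$, the curve $f_H:\mathbb C\to H$ is generic in $H$ over $K_f$, and $T_{f_H}\asymp T_f\ \|$.*

*Proof.* A meromorphic function integral over $\mathcal R_f$ is entire and slow. So $K_f$ is algebraically closed in $\mathcal M$, and the locus $X$ of $f$ over $K_f$ is geometrically irreducible.

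Let $x_1,x_2$ be the two copies of $f$ in $\operatorname{Frac}(K_f(f)\otimes_{K_f}K_f(f))$. The point $x_2-x_1$ is constant. By linear disjointness its locus $H=X-x_1$ over $K_f(x_1)$ is defined over $\mathbb C$. Since $(x_1,x_2)$ is generic in $X\times X$, we get $H-H=X-X\subset H$. Thus $H$ is a connected subgroup, and the image $f^\flat$ of $f$ in $A/H$ is $K_f$-rational.

It follows that $T_{f^\flat}$ is subpower, so $H\ne0$. By (2.2) and Lemma 2.1, $M(r,F^\flat)$ is subpower. Put $g=\exp(\sigma F^\flat)$, where $\sigma$ is a linear section of $V\to V/\operatorname{Lie}H$. The map $\exp$ has homogeneous coordinates that are entire of order at most two [Se]. So $g\in A(K_f)$ and $T_g$ is subpower. The curve $f_H=f-g$ has the stated properties, by (2.1). ∎

Let $\xi_j$ be the invariant vector fields dual to $\omega$. The derivation
$$\partial=\frac d{dz}+\sum_jF_j'\xi_j$$
satisfies $(\partial P)(z,f(z))=\frac d{dz}P(z,f(z))$.

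**Corollary 2.4** (of Theorem 3). *If $f$ is generic over $K_f$ and $\mathcal Z_{K_f}\ne A_{K_f}$ is reduced, then*
$$N(r;f^*\mathcal Z)-N_1(r;f^*\mathcal Z)\le T_f(r)^{1/2+\epsilon}\ \|.$$

*Proof.* Let $\mathcal I$ be the ideal of $\mathcal Z$, and define $\mathcal Z'$ by $\mathcal I+\partial\mathcal I$. The left side is at most $N(r;f^*\mathcal Z')$.

Suppose $\mathcal Z'_{K_f}$ has a component of codimension one. At its generic point $\mathcal I$ is the maximal ideal, by reducedness, and is stable under $\partial$. Then $\partial$ descends to the residue field and gives a nongeneric solution of $\omega(\partial x)=F'$. This contradicts Lemma 2.2. So Theorem 3 applies to $\mathcal Z'$. ∎

### Proof of Theorem 1 from Theorem 3

Use Lemma 2.3, and note that $f_H$ and $f$ have the same slow functions. Choose $0\ne h\in\mathcal R_f$ with $g\in A(\mathcal R_f[1/h])$. Pull $Z$ back by
$$H\ni x\longmapsto(x+g,F',\dots,F^{(k)})\in A\times V^k=J_k(A)$$
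and clear denominators. This gives a moving subscheme $\mathcal Z$ of $H$, with $f_H^*\mathcal Z=J_k(f)^*Z$ away from the zeros of $h$. Those zeros have subpower counting function.

Since $f_H$ is generic, $X_k(f)$ is $H$-invariant. The $K_f$-point $(f^\flat,F',\dots,F^{(k)})$ of $X_k(f)/H$ is generic over $\mathbb C$. So $\mathcal Z_{K_f}$ is a base change of the generic fibre of $Z\to X_k(f)/H$. It is therefore reduced, of codimension at least $\operatorname{codim}Z$.

Theorem 3 and Theorem A now give (2). Corollary 2.4 gives
$$(N_{l_0}-N_1)(r;J_k(f)^*Z)\le T_f(r)^{1/2+\epsilon}\ \|\tag{2.3}$$
for every $l_0$, and (1) follows from Theorem A.

For (3), let $f^\flat,D^\flat$ be the images of $f,D$ modulo the connected stabilizer of $D$. The closure of $D^\flat$ is big [NWY08, §3.2]. Theorem A and the First Main Theorem give
$$T_{f^\flat}(r)\ll N(r;f^*D)\ll T_f(r;L(\bar D))\ \|.$$
Apply (2.3) to $f^\flat,D^\flat$ and Theorem A to $f,D$. ∎

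## 3. The counting problem

Suppose that Theorem 3 fails. Let $\mathcal R$ be the differential ring generated over $\mathbb C$ by $z$, $F$ and the coefficients of $\mathcal Z$. Put $K=\operatorname{Frac}\mathcal R$.

By a diagonal argument, a subpower function is $T_f^{o(1)}$ outside a single set of finite measure. Also $\log r\ll\log T_f$. So Lemma 2.1 and (2.2) give $\epsilon_0>0$, radii $r_i\to\infty$, and numbers $T_i=T_f(r_i)$ and $L_i$ with the following properties. The divisor $f^*\mathcal Z$ has degree at least $T_i^{\kappa+\epsilon_0}$ in $|z|\le r_i$. Moreover, omitting the index $i$,
$$\begin{gathered}3+\log T\le L=T^{o(1)},\qquad M(r,F)+M(r,\pi F)^2\le T^{1+o(1)},\\ \log M(r+2r/L,g)\le L^{O(1)}\quad(g\in\mathcal R).\end{gathered}\tag{3.1}$$
Implied constants never depend on $i$.

From now on we use only (3.1) and the genericity of $f$ over $K$. Both pass to quotients of $A$, with the same $r,T,L,\mathcal R$.

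**Lemma 3.1.** *Let $\mathcal V\subset\mathcal R$ be a finite-dimensional normed space. There is $b$ such that each $g\in\mathcal V$ of norm one has a set $Y$ of at most $L^b$ zeros with*
$$|g(z)|\ge\big(e^{-1}\min\{1,\operatorname{dist}(z,Y)\}\big)^{L^b}\qquad(|z|\le r+r/L).$$

*Proof.* By compactness, $M(1,g)\gg1$. By Jensen's formula, $g$ has $L^{O(1)}$ zeros in $|z|<r+3r/(2L)$. Divide by their Blaschke product. Harnack's inequality bounds the quotient below by $e^{-L^{O(1)}}$ on $|z|\le r+r/L$. Each Blaschke factor has modulus at least $\operatorname{dist}(z,Y)/(4r)$, and $\log r\le L^{O(1)}$. ∎

**Lemma 3.2.** *If $\mathcal Z_K\ne A_K$, there is $m_0$ such that every disc of radius $e^{-L^{m_0}}$ centred in $|z|\le r$ contains $L^{O(1)}$ points of $f^*\mathcal Z$, counted with multiplicity.*

*Proof.* Cover $A_0$ by finitely many affine open sets $U$ over which $A$ is a trivial $G$-torsor. Choose compact subsets of them whose interiors still cover. On $U\times G$ take a nonzero equation of $\mathcal Z$,
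$$P=\sum_mP_m\chi^m,\qquad0\ne P_m\in\mathcal R\otimes\mathbb C[U],$$
where the $\chi^m$ are distinct characters. Since $\partial$ commutes with translations, $\partial^j(P_m\chi^m)=P_{mj}\chi^m$ with $P_{mj}\in\mathcal R\otimes\mathbb C[U]$.

For $y\in U(\bar K)$, the Taylor map
$$K[U\times G]\to\bar K[[\tau]],\qquad Q\mapsto\sum_j(\partial^jQ)(y,1)\,\tau^j/j!,$$
is a differential homomorphism. It is injective by Lemma 2.2. The Wronskian of the $P_m\chi^m$ is nonzero, because $K(A)\cong K(f)$ has constant field $\mathbb C$. Hence the rows $(P_{mj}(y))_{j\ge0}$ are linearly independent for every $y$. By the Nullstellensatz, the columns generate the whole free $K[U]$-module. Clearing denominators gives
$$h\chi^m=\sum_{j\le l}B_{mj}\,\partial^jP,\qquad0\ne h\in\mathcal R,\quad B_{mj}\in\mathcal R\otimes\mathbb C[U].\tag{3.2}$$

Put $\delta=e^{-L^{m_0}}$ and let $|z_0|\le r$. For large $m_0$, $F$ varies by $o(1)$ on $|z-z_0|\le10\delta$. So $\pi f$ maps this disc into a fixed compact subset of some $U$, and each $\chi^m(f)$ varies by a bounded factor.

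Put $p(z)=P(z,f(z))$ and $\mu=\max_m|\chi^m(f(z_0))|$. Then $|p|\le e^{L^{O(1)}}\mu$ on the disc. By Lemma 3.1, $|h|\ge e^{-L^{O(1)}}$ at some point within $\delta$ of $z_0$. By (3.2) and Cauchy's inequality, $|p|\ge e^{-L^{O(1)}}\mu$ at some point within $2\delta$ of $z_0$. Jensen's formula completes the proof. ∎

Let $\Sigma_i$ be the support of $f^*\mathcal Z$ in $|z|\le r_i$. By Lemma 3.2, the following statement gives the desired contradiction.

**Proposition 3.3.** *If $\mathcal Z$ is defined over $\mathcal R$ and $\operatorname{codim}\mathcal Z_K\ge s$, then $|\Sigma_i|\le T_i^{\kappa+o(1)}$.*

Sections 4–7 prove it.

## 4. A generic intersection point

### The valued ultrapower

Put $\Sigma=\bigsqcup_i\Sigma_i$. The *size* of $S\subset\Sigma$ is
$$\limsup_i\frac{\log|S\cap\Sigma_i|}{\log T_i}.$$
For $\alpha\ge0$, the sets of size at most $\alpha$ form an ideal. An ultrafilter $\mathcal U$ on $\Sigma$ is *$\alpha$-wide* if it contains none of them. Every set of size greater than $\alpha$ belongs to an $\alpha$-wide ultrafilter. Fix such an ultrafilter; "a.e." will mean "on a set in $\mathcal U$".

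Let $\mathbb K=\mathbb C^\Sigma/\mathcal U$. Let $C\subset\mathbb K$ consist of the classes of functions taking $L_i^{O(1)}$ values on $\Sigma_i$. Both fields are algebraically closed. The set
$$\mathcal O=\{a:\ |a|\le e^{L^m}\text{ a.e., for some }m\}$$
is a valuation ring of $\mathbb K$, with maximal ideal
$$\mathfrak m=\{a:\ |a|\le e^{-L^m}\text{ a.e., for each }m\}.$$
Let $\mathbf k$ and $\mathbf k_0$ be the residue fields of $\mathbb K$ and $C$. We write $\tilde a$ for the residue of $a$, and $\equiv$ for congruence modulo $\mathfrak m$.

Let $\zeta\in\mathbb K$ be the class of the function $z$. Lemma 3.2 and wideness give
$$|\zeta-c|>e^{-L^{m_0+1}}\quad\text{a.e., for each }c\in C.\tag{4.1}$$

**Lemma 4.1.** *Evaluation at $\zeta$ embeds $K$ in $\mathcal O$. The image of $K$ in $\mathbf k$ is linearly disjoint from $\mathbf k_0$ over $\mathbb C$.*

*Proof.* By (3.1), $\mathcal R$ maps into $\mathcal O$. Suppose $\sum c_jg_j(\zeta)\equiv0$, where the $g_j\in\mathcal R$ are linearly independent and the $c_j\in C\cap\mathcal O$ are not all in $\mathfrak m$. Normalize $\sum c_jg_j$ and apply Lemma 3.1 pointwise. The point of $Y$ nearest to $\zeta$ defines an element of $C$ that violates (4.1). ∎

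We identify $K$ with its image. Then $x=f(\zeta)$ is a point of $\mathcal Z_K(\mathbb K)$.

Fix a compact set $\mathcal B\subset\Lambda_{\mathbb R}$ with $\Lambda+\mathcal B=\Lambda_{\mathbb R}$. On $\Sigma$ write
$$F(z)=\lambda(z)+w(z),\qquad\lambda(z)\in\Lambda,\quad w(z)\in\mathcal B+\mathbb R^q.$$
By (3.1),
$$|\lambda|+|w|+|\pi\lambda|^2\le T^{1+o(1)}.\tag{4.2}$$
Let $\nu$ be the vector of integer coordinates of $\lambda$ in a basis of $\Lambda$, and put $t=\operatorname{trdeg}_CC(\nu)$. Call $\mathcal U$ *minimal* if it minimizes $t$ among $\alpha$-wide ultrafilters.

A $C$-derivation $D$ of $\mathbb K$ is *admissible* if
$$Dg=g'D\zeta\quad(g\in K),\qquad\omega(Dx)=Dw.$$
These derivations form a $\mathbb K$-vector space. They satisfy
$$\omega(Dx)=F'D\zeta-D\lambda.\tag{4.3}$$

**Proposition 4.2.** *Let $\mathcal U$ be minimal.*

(a) *There is an admissible derivation with $D\zeta=1$.*

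(b) *Every $C$-derivation $C(\nu)\to\mathbb K$ extends to an admissible derivation.*

We assume $\mathcal U$ minimal until the end of §6, and number the coordinates so that $\nu_1,\dots,\nu_t$ is a transcendence basis. We first construct derivations on $\mathbf k$ and then lift them.

### Local coordinates

Let $\rho$ be the $\mathbb R^q$-component of $w$. Consider the $m\in\mathbb Z^q$ for which $m\cdot\rho$ differs from an element of $C$ by a bounded function. They form a saturated subgroup. Choose coordinates on $G$ in which it is spanned by the last $q-q'$ basis vectors. A bounded function has a limit along $\mathcal U$, so
$$w=v+w_C+(\rho_1,\dots,\rho_{q'},0,\dots,0),$$
where $w_C\in C^n$ and $v\to0$ along $\mathcal U$. Put $y=\exp v$ and $b_j=e^{\rho_j}$ for $j\le q'$. Then
$$x=y+\exp(w_C)+(b_1,\dots,b_{q'},1,\dots,1).\tag{4.4}$$

The valuations of the $b_j$ are $\mathbb Q$-linearly independent modulo the value group of $C$. Indeed, if $b^m/c$ is a unit with $c\in C$, then $|m\cdot\rho-\log|c||\le L^{O(1)}$. The integer part of this difference lies in $C$, so $m=0$.

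Choose an affine neighbourhood $A^\circ\subset\mathbb C^N$ of the identity, with the identity at the origin, on which $dy_1,\dots,dy_n$ is a basis of one-forms. Write $\omega_j=\sum_{l\le n}\omega_{jl}(y)\,dy_l$ with polynomial coefficients.

Fix a small $\delta_0>0$. On $A^\circ\cap\{|y|<3\delta_0\}$ the logarithm is a convergent power series $\Psi(y)=\Psi(y_1,\dots,y_n)$, and $\partial_l\Psi_j=\omega_{jl}$ there. Set
$$\vartheta_j=v_j-\Psi_j(y),\qquad\theta_j=dv_j-\sum_l\omega_{jl}(y)\,dy_l.$$
Here $v,y$ also denote coordinate variables. We have $d\vartheta_j=\theta_j$ at points with $y\in A^\circ$ small.

A *tame function* is a polynomial, with coefficients in $C\cap\mathcal O$, in the following: finitely many variables including $z,v,y$; finitely many functions $g(z)$ with $g\in\mathcal R$; and $\Psi(y)$. After choosing representatives of its coefficients, it gives $L_i^{O(1)}$ ordinary holomorphic functions for each $i$.

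Consider a region where $|z|\le r+r/L$, $|y|\le2\delta_0$, and the other variables are bounded by $e^{L^{O(1)}}$. By (3.1) and Taylor expansion, a tame function has two properties there.

- Its derivatives of order at most two are bounded by $e^{L^{O(1)}}$.
- For each fixed $m$, it is within $e^{-L^m}$, in $C^1$-norm, of a polynomial of degree $L^{O(1)}$.

### Two semialgebraic lemmas

The *complexity* of a semialgebraic set is the sum of the degrees of its defining polynomials. We use two known facts, in a fixed number of variables.

- Projections, boundaries, semialgebraic sections and numbers of connected components obey polynomial complexity bounds [BPR].
- For fixed $h$, a set of dimension at most $j$ and complexity $d\ge2$ in the unit cube is covered by $d^{O(1)}$ images of maps on $(0,1)^j$ of $C^h$-norm at most one. This is the Yomdin–Gromov lemma; see [BN].

**Lemma 4.3.** *Let $P=(P_l)$ be a fixed number of real polynomials of degree at most $d\ge2$ on $\mathbb R^N$. Let $X$ be the set of $a$ with $|a|\le R$ and $|P(a)|\le\eta$ for which there are $\alpha_l\in\mathbb R$ and $\beta\in\mathbb R^t$ with*
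$$|\alpha_l|\le R,\qquad|\beta|\ge1,\qquad\Big|\sum\alpha_l\nabla P_l(a)-(\beta,0)\Big|\le\eta.$$
*Then the projection $X_0$ of $X$ to the first $t$ coordinates lies within distance $d^{O(1)}R\eta$ of a semialgebraic set of dimension less than $t$ and complexity $d^{O(1)}$.*

*Proof.* Choose a section $\sigma:X_0\to X$ of complexity $d^{O(1)}$. Suppose $X_0$ contains an axis-parallel cube of side $\delta$. On each axis-parallel segment, the components of $\sigma$ and $P\circ\sigma$ are monotone on $d^{O(1)}$ pieces. Averaging over the cube gives a point of differentiability where
$$|\nabla\sigma|\le d^{O(1)}R/\delta,\qquad|\nabla(P\circ\sigma)|\le d^{O(1)}\eta/\delta.$$
Pair the defining relation with the vectors $\partial_j\sigma$. This gives $1\le|\beta|\le d^{O(1)}R\eta/\delta$. So the boundary of $X_0$ is the required set. ∎

**Lemma 4.4.** *Given $t$ and $\epsilon>0$, there are $m,b$ with the following property for all large $B$. Let $Y\subset\mathbb R^t$ be semialgebraic, of dimension less than $t$ and complexity $d\ge2$. The integer points of norm at most $B$ within distance $B^{-b}$ of $Y$ lie on at most $d^bB^\epsilon$ hypersurfaces of degree at most $m$.*

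*Proof.* The case $t=1$ is clear. For $t>1$, rescale $Y\cap[-2B,2B]^t$ and cover it by $d^{O(1)}$ Yomdin–Gromov charts. Subdivide their domains into cubes of side $\delta=B^{-\epsilon/t}$.

Let $M=\binom{m+t}t$. Evaluate the $M$ monomials of degree at most $m$ at $M$ points of $Y$ coming from one cube. For sufficiently smooth charts, the Taylor expansion estimate of [BP] (see [PW, §6]) bounds the determinant by
$$O\big(B^{mM}\delta^{\gamma M^{t/(t-1)}}\big),\qquad\gamma=\gamma(t)>0.$$
For large fixed $m$ this is $o(1)$, because $M^{1/(t-1)}/m\to\infty$. If $b>mM$, moving the points by $B^{-b}$ changes the determinant by $o(1)$. So the corresponding integer determinants vanish, and one hypersurface suffices for each cube. ∎

### Derivations of the residue field

We use the following *gradient criterion* for fields $E_0\subset E$ of characteristic zero. A relation $\sum\gamma_j\,da_j=0$ holds in $\Omega_{E/E_0}$ exactly when $\gamma$ is an $E$-linear combination of gradients at $a$ of polynomials over $E_0$ vanishing at $a$.

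Call a $\mathbf k_0$-derivation of $\mathbf k$ *good* if it annihilates the forms $dg-g'd\zeta$ for $g\in K$ and the forms $\theta_j(\tilde v,\tilde y)$.

**Lemma 4.5.** *Good derivations take arbitrary values on $\tilde\nu_1,\dots,\tilde\nu_t$. There is also a good derivation with $\tilde D\zeta=1$.*

*Proof.* If the first assertion fails, some form $\sum_{j\le t}\tilde\beta_j\,d\tilde\nu_j$, with one $\beta_j=1$, is a combination of finitely many of the forms above. Let $a$ list $\nu_1,\dots,\nu_t,\zeta,v,y$ and the finitely many elements $g(\zeta)$ involved. We may take each $g$ in $\mathcal R$.

The gradient criterion gives tame functions $\Phi_l$ and elements $\alpha_l\in\mathcal O$ with
$$\Phi_l(a)\equiv0,\qquad\sum\alpha_l\,d\Phi_l(a)\equiv\sum_{j\le t}\beta_j\,da_j.$$
Here the $\Phi_l$ are polynomials over $C\cap\mathcal O$, functions $a_j-g(z)$, and the $\vartheta_j$. The second congruence is between covectors.

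Take real parts, add the equations $\operatorname{Im}a_j=0$ for $j\le t$, and approximate by polynomials. For any fixed $m$, the point $a$ then lies a.e. in a set $X$ as in Lemma 4.3. We have $\eta=e^{-L^m}$ and $d=L^{O(1)}$, while $R=e^{L^{O(1)}}$ is independent of $m$. There are $L^{O(1)}$ possible sets $X$ for each $i$. Fix $m$ so that the distance in Lemma 4.3 is at most $e^{-L^2}$. This is eventually smaller than every fixed power of $1/T$.

Choose $S\in\mathcal U$ on which all this holds. Shrink $S$ so that each remaining $\nu_j$ satisfies on $S$ a fixed equation over $C[\nu_1,\dots,\nu_t]$ with nonvanishing leading coefficient.

Apply Lemma 4.4 with $B=T^2$ and $2\epsilon<\operatorname{size}(S)-\alpha$. By pigeonholing, there is $S'\subset S$ of size greater than $\alpha$ on which $(\nu_1,\dots,\nu_t)$ lies on a hypersurface of bounded degree depending only on $i$. An $\alpha$-wide ultrafilter containing $S'$ has smaller $t$. This contradicts minimality.

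If the second assertion fails, we get the same congruences with $dz$ on the right. Apply Lemma 4.3 with the single coordinate $\operatorname{Re}z$, and then with $\operatorname{Im}z$. For any fixed $m$, this puts $\zeta$ within $e^{-L^m}$ of an element of $C$, contrary to (4.1). ∎

## 5. A coefficient field adapted to the logarithm

A *coefficient field* is a subfield of a valuation ring that maps onto the residue field. In an algebraically closed valued field of residue characteristic zero, every subfield of the valuation ring extends to a coefficient field.

Choose one for $C$ containing $\mathbb C$, and identify it with $\mathbf k_0$. By Lemma 4.1, the field
$$\mathbf k_1=\operatorname{Frac}(\mathbf k_0\otimes_{\mathbb C}K)$$
lies in $\mathcal O$. It carries the derivation $\partial_z$ that extends $d/dz$ and kills $\mathbf k_0$.

**Lemma 5.1.** *There is a coefficient field of $\mathbb K$ containing $\mathbf k_1$ in which the lifts $v^*,y^*$ of $\tilde v,\tilde y$ satisfy $v^*-\Psi(y^*)\in C^n$.*

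*Proof.* Put $p=(v,y)$, and let $I$ be the ideal of $\tilde p$ over $\mathbf k_1$. Choose polynomials $Q_l$ that generate $I$ locally at $\tilde p$ and have independent differentials $d_pQ_l$ there. Add a maximal subset of the $\theta_j$, say $\theta_1,\dots,\theta_{n'}$, that keeps these covectors independent.

Take a good derivation with $\tilde D\zeta=1$. The vector $(1,\tilde D\tilde p)$ is annihilated by every $\theta_j$ and by every
$$dQ_l=(\partial_zQ_l)\,dz+d_pQ_l.$$
Hence at $\tilde p$ each $\theta_j$ is a combination of the $dQ_l$ and $\theta_1,\dots,\theta_{n'}$, *including the $dz$-component*.

Clear denominators, so that the $Q_l$ lie in the polynomial ring $\mathcal P$ over $\mathbf k_0\otimes\mathcal R$. There is $h\in\mathcal P$ with $h(\tilde p)\ne0$ such that, modulo the $Q_l$, it annihilates the equations of $A^\circ$ and satisfies
$$h\theta_j\in\sum_l\mathcal P\,dQ_l+\sum_{l\le n'}\mathcal P\,\theta_l\qquad(1\le j\le n).\tag{5.1}$$

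Introduce a variable $p_0$ and the tame system
$$\Phi=\big((Q_l),\ \vartheta_1,\dots,\vartheta_{n'},\ p_0h-1\big).$$
At $a=(\zeta,p,1/h(p))$ we have $\Phi(a)\equiv0$. Some maximal minor $J$ of the Jacobian, not using the $z$-column, is a unit at $a$.

The preceding polynomial identities involve finitely many elements of $C$. So they hold a.e. for the corresponding ordinary functions. By (5.1), every $\vartheta_j$ is then locally constant on the complex manifold
$$W=\{\Phi=0,\ J\ne0,\ |y|<2\delta_0\}.$$

Choose $m_1$ with $|a|\le e^{L^{m_1}}$ and $|J(a)|\ge3e^{-L^{m_1}}$ a.e. Work in the region where $|z|\le r$, $|y|\le\delta_0$, and the norm is at most $e^{L^{m_1}}$. For a large fixed $m_2$, consider its subset
$$X'=\{|\Phi|\le3e^{-L^{m_2}},\ |J|\ge e^{-L^{m_1}}\}.$$
The inverse Jacobian on $X'$, and the second derivatives of $\Phi$ nearby, are bounded by $e^{L^{O(1)}}$ independently of $m_2$. Newton's iteration in the variables of $J$ therefore converges uniformly on $X'$. Its limit is a continuous map $\mathcal N:X'\to W$ that preserves $z$ and satisfies
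$$|\mathcal N(a')-a'|\le e^{L^{O(1)}}|\Phi(a')|.$$

Approximate $\Phi$ and $J$ by polynomials, and use the constant $2$ in both inequalities defining $X'$. This gives a semialgebraic set $X$ of complexity $L^{O(1)}$ with $a\in X\subset X'$ a.e. For each $i$ there are $L^{O(1)}$ such sets, each with $L^{O(1)}$ connected components. The function $\vartheta\circ\mathcal N$ is constant on each component. Hence $\vartheta(\mathcal N(a))\in C^n$.

Let $p^*=(v^*,y^*)$ be the $p$-part of $\mathcal N(a)$. Then $p^*\equiv p$ and $Q_l(p^*)=0$. Since the $Q_l$ generate $I$ locally at $\tilde p$, all of $I$ vanishes at $p^*$. So reduction is injective on $\mathbf k_1[p^*]$, and $\mathbf k_1(p^*)\subset\mathcal O$. Extend this field to a coefficient field. ∎

We identify $\mathbf k$ with this coefficient field, and write $a^*$ for the lift of $\tilde a$.

## 6. Lifting derivations

**Lemma 6.1.** *Let $\tilde D$ be a $\mathbf k_0$-derivation of $\mathbf k$. Let $u$ be a finite tuple in $\mathfrak m$ of length at least $n$, and write $\Psi(u)=\Psi(u_1,\dots,u_n)$. Then $\tilde D$ extends to a $C$-derivation $D$ of $\mathbb K$ such that*
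$$Du_l\in\mathfrak m\ \text{ for all }l,\qquad D\Psi(u)=\sum_{l\le n}\partial_l\Psi(u)\,Du_l,$$
*and the $Db_j/b_j$ take arbitrarily prescribed values in $\mathcal O$.*

*Proof.* Let $(a_h)$ be a transcendence basis of $\mathbf k/\mathbf k_0$, and put
$$\eta_j=d\Psi_j(u)-\sum_l\partial_l\Psi_j(u)\,du_l.$$

**Claim.** Suppose that in $\Omega_{\mathbb K/\mathbb C}$ there is a finite relation
$$\sum\alpha_h\,da_h+\sum\beta_j\frac{db_j}{b_j}+\sum\gamma_l\,du_l+\sum\gamma_j'\eta_j=\sum_{h=1}^M\delta_h\,dc_h,\tag{6.1}$$
where $c_h\in C$ and all $\alpha_h,\beta_j,\gamma_l$ lie in $\mathcal O$. Then all $\alpha_h,\beta_j$ lie in $\mathfrak m$.

Suppose instead that one of them is a unit.

*Step 1: removing the right side.* By the gradient criterion, (6.1) is witnessed by finitely many polynomial equations over $\mathbb C$ among the elements occurring in it and some auxiliary elements. Fix the $c_h$. Call a *solution* any choice of the remaining elements, with $\Psi$ and its derivatives evaluated at the new $u$, such that:

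- these equations hold, and the $b_j$ are nonzero;
- $a,\alpha,\beta,\gamma$ lie in $\mathcal O$, and $u$ lies in $\mathfrak m$;
- the chosen coefficient is a unit.

Let $Q$ be a polynomial over $C\cap\mathcal O$ with nonzero reduction. Take also finitely many pairs $(m,c')$ with $0\ne m\in\mathbb Z^{q'}$ and $c'\in C^\times$. For our given solution, $Q(a)$ is a unit and each $b^m/c'$ has nonzero valuation.

There is also a solution *in $C$* with these properties. To see this, note that the properties follow from a countable list of pointwise equations and inequalities, each true a.e., involving finitely many parameters from $C$. Partition $\Sigma_i$ according to the values of those parameters. In each of the $L^{O(1)}$ classes, choose a point satisfying the longest initial segment of the list. Use the values of our solution at that point on the whole class. The result lies in $C$ and satisfies each condition a.e.

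Now regard $C$ as a valued field with constants for $\mathbb C$ and with function symbols for all convergent complex power series, evaluated on the maximal ideal. The existence statements just proved are first-order, once the degree of $Q$ and the list of exponents $m$ are fixed. In a sufficiently saturated elementary extension $(C',\mathcal O',\mathfrak m')$ we can therefore choose $M+1$ solutions successively so that:

- all their $a$'s together have algebraically independent residues over $\mathbb C$;
- all their $b$'s together have $\mathbb Q$-independent valuations.

Their $M+1$ vectors $(\delta_h)$ are linearly dependent. Scale a dependence relation so that its coefficients lie in $\mathcal O'$ and one equals $1$. Combining the identities gives a relation of the form (6.1) in $\Omega_{C'/\mathbb C}$, with longer tuples and with right side zero. One of its coefficients $\alpha_h,\beta_j$ is still a unit.

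*Step 2: a contradiction.* If some $\tilde\beta_j\ne0$, choose a $\mathbb Q$-linear functional $\varphi$ on the residue field such that $m=(\varphi(\tilde\beta_j))_j$ is a nonzero integer vector. After changing sign, $b^m\in\mathfrak m'$.

Let $R\subset\mathcal O'$ be generated by the values of all convergent power series at $u$, together with the following finitely many elements: $a,\alpha,\beta,\gamma$; a nonzero element of $\mathfrak m'$; the element $b^m$, if it was chosen; and each $b_j,\gamma_j'$ or its inverse. This ring is a Noetherian domain. Our relation holds over $\operatorname{Frac}R$, by the gradient criterion.

A Noetherian local domain that is not a field is dominated by a discrete valuation ring of its fraction field [St, Tag 00PH]. Apply this to $R_{R\cap\mathfrak m'}$ and complete. We obtain a $\mathbb C$-embedding $R\subset\mathbf k'[[\tau]]$ with $R\cap(\tau)=R\cap\mathfrak m'$.

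The derivation $\tau\,d/d\tau$, and the coefficientwise $\mathbb C$-derivations, preserve every ideal $(\tau^h)$. By Taylor's formula they obey the chain rule for convergent power series in $u$. So they annihilate all the $\eta_j$.

Apply $\tau\,d/d\tau$ to the relation and reduce modulo $\tau$. This gives $\sum\tilde\beta_j\operatorname{ord}_\tau b_j=0$. If $\tilde\beta\ne0$, applying $\varphi$ gives $\operatorname{ord}_\tau b^m=0$, which is false. Hence $\tilde\beta=0$.

The coefficientwise derivations now give $\sum\tilde\alpha_h\,d\tilde a_h=0$ in $\Omega_{\mathbf k'/\mathbb C}$. Algebraic independence forces $\tilde\alpha=0$. This contradiction proves the Claim.

*Step 3: linear algebra.* Work in $\Omega_{\mathbb K/C}$ modulo the $\eta_j$. Scale any nonzero relation among the $da_h$, $db_j/b_j$ and $du_l$ so that its coefficients lie in $\mathcal O$ and one is a unit. By the Claim, it expresses some $du_l$ as an $\mathcal O$-combination of the other $du$'s plus an $\mathfrak m$-combination of the $da_h$ and $db_j/b_j$.

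Discard this $du_l$ and repeat until the family is independent. Give $da_h$ the value $\tilde Da_h$, give $db_j/b_j$ its prescribed value, and give the remaining $du_l$ the value zero. Extend to a linear functional. The resulting derivation extends $\tilde D$, and back substitution shows that every $Du_l$ lies in $\mathfrak m$. ∎

### Proof of Proposition 4.2

The point $y'=y-y^*$, formed with the group law, has coordinates in $\mathfrak m$. By Lemma 5.1,
$$\Psi(y')=v-\Psi(y^*)\in v-v^*+C^n.$$
Apply Lemma 6.1 with
$$u=(y_1',\dots,y_n',\ \rho-\rho^*,\ \nu-\nu^*).$$
If $\tilde D$ is good, any resulting extension $D$ satisfies $Dg=g'D\zeta$ for $g\in K$, and
$$\omega(Dy)=\omega(Dy^*)+\omega(Dy')=Dv^*+D\Psi(y')=Dv.$$
By (4.4), $D$ is admissible as soon as the quantities
$$E_j(D)=Db_j/b_j-D\rho_j\qquad(j\le q')$$
vanish.

Let $D_0$ extend $\tilde D$ with $D_0b_j/b_j=\tilde D\rho_j^*$. For $1\le l\le q'$, let $D_l$ extend the zero derivation with $D_lb_j/b_j=\delta_{jl}$. Then $E_j(D_0)\equiv0$ and $E_j(D_l)\equiv\delta_{jl}$. So $D=D_0+\sum\mu_lD_l$ is admissible for suitable $\mu_l\in\mathfrak m$. It satisfies
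$$D\zeta=\tilde D\zeta,\qquad D\nu\equiv\tilde D\nu^*.$$

Lemma 4.5 now gives (a). It also gives $t$ admissible derivations whose matrix on $\nu_1,\dots,\nu_t$ is congruent to the identity. Their linear combinations give (b). ∎

## 7. Completion of the proof

We use three published results.

**Ax's theorem** ([Ax]; in this form [Ki, Theorem 3.8]). Let $\Delta$ be a set of $\mathbb C$-derivations of an algebraically closed field, with common constant field $E$. Suppose $\omega(Dx)=Dw$ for all $D\in\Delta$. Let $H$ be a minimal connected algebraic subgroup such that $(w,x)$ is $E$-rational modulo $\operatorname{Lie}H\times H$. Then
$$\operatorname{trdeg}_EE(w,x)\ge\dim H+\operatorname{rank}(Dw)_{D\in\Delta}.$$
By rigidity of semi-abelian varieties, $H$ is defined over $\mathbb C$.

**Curves** ([BP], [P]). An irreducible affine curve of degree $d$ has $O(B^{1/d+\epsilon})$ integer points of norm at most $B$.

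**Surfaces** ([V, Theorem 1.2], building on work of Salberger). An irreducible affine surface over $\mathbb Q$ of degree at least four that is not a cylinder over a curve has $O(B^{1+\epsilon})$ integer points of norm at most $B$.

The implied constants depend only on the degree, the ambient dimension and $\epsilon$. Recall also that if a variety is not defined over $\mathbb Q$, its rational points lie in its intersection with a distinct conjugate.

**Lemma 7.1.** *Let $\Gamma\subset V$ be an irreducible curve of degree at most $d$. Suppose the direction $U$ of its affine span is not the Lie algebra of an algebraic subgroup of dimension less than $s$. Then*
$$\#\{\lambda\in\Gamma\cap\Lambda:\ |\lambda|\le B,\ |\pi\lambda|\le B^{1/2}\}\ll_{A,d,\epsilon}B^{\kappa+\epsilon}.$$

*Proof.* First let $A$ be a torus, so that $V=\Lambda_{\mathbb C}$. If $\Gamma$ is not defined over $\mathbb Q$, there are $O(1)$ points. Otherwise $U$ is the Lie algebra of a subtorus. Then $\deg\Gamma\ge\dim U\ge s$, and the curve bound applies.

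Now let $A$ be arbitrary and $\kappa=1/2$. Suppose $\Gamma$ is a line. The group $U\cap\Lambda$ has rank at most one, since otherwise $U$ is the Lie algebra of an elliptic curve. A nonzero generator $\mu$ has $\pi\mu\ne0$, since otherwise $U$ is the Lie algebra of a subtorus. As $\pi\mu$ is a period of $A_0$, there are $O(B^{1/2})$ points.

If $\Gamma$ is not a line, then
$$Y=\Gamma\times\bar\Gamma\subset V\times\bar V=V\otimes_{\mathbb R}\mathbb C$$
is an irreducible surface of degree $(\deg\Gamma)^2\ge4$ containing no line. Our points lie in $Y\cap\Lambda_{\mathbb C}$. Unless $Y$ is contained in $\Lambda_{\mathbb C}$ and defined over $\mathbb Q$, they lie in a subset of $Y$ of dimension at most one and bounded degree. The curve bound then gives $O(B^{1/2+\epsilon})$.

In the remaining case $\Gamma\subset\Lambda_{\mathbb R}$. So $\operatorname{Re}\ell$ vanishes on $\Gamma$, and $\ell$ is constant on $\Gamma$. The points being counted are therefore within $O(B^{1/2})$ of one another. Translate by one of them and apply the surface bound. ∎

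### Proof of Proposition 3.3

We use induction on $n=\dim A$. Suppose $\Sigma$ has size greater than $\kappa$. Wide ultrafilters then exist, and for each of them $x\in\mathcal Z_K(\mathbb K)$. Hence
$$\operatorname{trdeg}_KK(x)\le n-s.\tag{7.1}$$
This already disposes of the case $n<s$.

*Step 1: the fibres of $\lambda$ on $\Sigma_i$ have $T_i^{o(1)}$ points.* Otherwise, choosing a largest fibre for each $i$ gives a set of positive size. A $0$-wide ultrafilter containing it has $t=0$ and is minimal. Proposition 4.2(a) and (4.3) give $D\zeta=1$ and $\omega(Dx)=F'$. By Lemma 2.2, this contradicts (7.1).

Now fix a minimal $\kappa$-wide ultrafilter, and an admissible derivation $D_*$ with $D_*\zeta=1$.

*Step 2: $d:=\operatorname{trdeg}_CC(\lambda)$ equals one.* Let $\Delta$ consist of the admissible derivations with $D\zeta=0$. Its constant field $E$ contains $C$ and $K$. By Proposition 4.2(b), the vectors $Dw=-D\lambda$ for $D\in\Delta$ have rank at least $d-1$.

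Take $H$ from Ax's theorem and put $h=\dim H$. Denote images modulo $H$ by $\flat$. Then $x^\flat$ and $\lambda^\flat$ are $E$-rational, and
$$h+d-1\le\operatorname{trdeg}_EE(\lambda)+\operatorname{trdeg}_EE(x).\tag{7.2}$$

Suppose $\lambda^\flat$ is $C$-rational. Then $\omega(D_*x^\flat)=(F^\flat)'$, so $x^\flat$ is generic over $K$ by Lemma 2.2. By (7.1), $\operatorname{trdeg}_EE(x)\le h-s$. Now (7.2) gives $s\le1$, a contradiction.

So $\lambda^\flat$ is not $C$-rational, and $\operatorname{trdeg}_EE(\lambda)\le d-1$. By (7.2), $\operatorname{trdeg}_EE(x)\ge h$. Consequently
$$\operatorname{trdeg}_KK(x^\flat)\le\dim(A/H)-s.$$
Spread out the locus of $x^\flat$ over $\mathcal R$. It has codimension at least $s$ and contains $f^\flat(z)$ a.e. If $h>0$, this contradicts the induction hypothesis.

Thus $H=0$ and $\lambda$ is $E$-rational. The rank above is then zero, so $d\le1$. Since $\lambda$ is not $C$-rational, $d=1$.

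*Step 3: counting.* The locus of $\lambda$ over $C$ is an irreducible curve. Choose a basis $\mu$, over $C$, of the direction of its affine span. By Łoś's theorem, $\lambda(z)$ lies a.e. on an irreducible complex curve $\Gamma_z$ of the same degree, whose direction $U_z$ has basis $\mu(z)$. For each $i$ there are $L_i^{O(1)}$ such curves.

In a differentially closed extension of $K$, consider the following condition on a tuple $\mu$ of constant vectors:
$$\text{there is }x'\in\mathcal Z_K\text{ with }\omega(\partial x')-F'\in\operatorname{span}(\mu).\tag{7.3}$$
Differentially closed fields have quantifier elimination. So (7.3) is a Boolean combination of polynomial equations in $\mu$ over $K$. By linear disjointness from the constants, these equations can be taken over $\mathbb C$.

By (4.3), condition (7.3) holds for our $\mu$ in a differential closure of $(\mathbb K,D_*)$. It therefore holds for $\mu(z)$ a.e.

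For such $z$, suppose $U_z=\operatorname{Lie}H'$ with $\dim H'<s$. By Lemma 2.2, the image of $x'$ in $A/H'$ is generic over $K$. This contradicts $\dim\mathcal Z_K\le n-s$.

So Lemma 7.1 applies to $\Gamma_z$ a.e. By (4.2), on some set $S\in\mathcal U$ the function $\lambda$ takes at most $T_i^{\kappa+o(1)}$ values for each $i$. By Step 1, $S$ has size at most $\kappa$, contrary to wideness. ∎

This proves Theorem 3, and hence Theorem 1.

## 8. Optimality

*Proof of Proposition 2.* The construction develops [NWY02, Example 5.36]. By the First Main Theorem, it suffices to bound counting functions from below.

For $\mathbb G_m^n$, take
$$F=2\pi i\,(z,z^2,\dots,z^s,a_1z,\dots,a_{n-s}z),$$
with $1,a_1,\dots,a_{n-s}$ linearly independent over $\mathbb Q$. Let $Z=\{x_1=\dots=x_s=1\}$. Then $T_f\asymp r^s$ and $f(\mathbb Z)\subset Z$, so $N(r;f^*Z)\gg T_f^{1/s}$.

Now let $\dim A\ge2$. There is a quotient $A^\flat=A/H$, with $H$ connected, that is either a surface or a simple abelian variety of dimension at least two. We first construct a dense curve $f^\flat=\exp F^\flat$ in it with
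$$N_1(r;(f^\flat)^*\{0\})\gg T_{f^\flat}(r)^{1/2}.$$
Density will follow from the logarithmic Bloch–Ochiai theorem: the Zariski closure of an entire curve is a coset [N81].

If some period $\mu$ spans a Zariski dense one-parameter subgroup, take $F^\flat=z\mu$. Then $T_{f^\flat}\asymp r^2$ and $f^\flat(\mathbb Z)=0$.

Otherwise $A^\flat$ is a surface, and every nonzero period spans the Lie algebra of a one-dimensional algebraic subgroup. Take $F^\flat=z\mu_1+z^2\mu_2$ with $\mathbb C$-independent periods $\mu_1,\mu_2$. There are two cases.

- If $A^\flat$ is not abelian, choose $\mu_2$ in the toric part. Again $T_{f^\flat}\asymp r^2$ and $f^\flat(\mathbb Z)=0$.
- If $A^\flat$ is abelian, then $T_{f^\flat}\asymp r^4$. The rational span of the periods is $Q_1\mu_1\oplus Q_2\mu_2$, for two-dimensional $\mathbb Q$-spaces $Q_j\subset\mathbb C$ containing $1$. The period $\mu_1+\mu_2$ shows that $Q_1=Q_2$. The vectors $\mu_1+a\mu_2$ with $a\in Q_1$ show that $aQ_1\subset Q_1$. So $Q_1$ is an imaginary quadratic field, and $f^\flat$ vanishes on a lattice in $\mathbb C$.

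Choose a linear section $\sigma$ of $V\to\operatorname{Lie}A^\flat$ that respects the toric parts. Put $F=\sigma F^\flat+z\xi$ with $\xi\in\operatorname{Lie}H$. By (2.1), $T_f\asymp T_{f^\flat}$.

There are countably many proper connected algebraic subgroups of $A$. Each contains $f(\mathbb C)$ only for $\xi$ in a proper, possibly empty, affine subspace of $\operatorname{Lie}H$. So some $\xi$ makes $f$ Zariski dense.

Take $Z=H$, and let $D$ be the pull-back of a reduced divisor on $A^\flat$ that is singular at $0$. Then
$$N(r;f^*Z)\gg T_f(r)^{1/2},\qquad(N-N_1)(r;f^*D)\gg T_f(r)^{1/2}.$$
Since $T_f(r;L(\bar D))\ll T_f(r)$, none of the exponents can be lowered. ∎
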